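\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,microtype,hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\edim}{edim}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

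\title[Rationality of lines via Henselian degenerations]{Rationality of lines via Henselian degenerations: everywhere tangent lines, double covers, and flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend to all dimensions the theorem of Pl\"ucker that the $28$ bitangents of a plane quartic can all be real. For every $n\geq 2$ there is a smooth real hypersurface of degree $4n-4$ in $\PP^n$ whose everywhere tangent lines are simple and real, and have only real points of tangency. In particular, all $14752$ quadritangents of an octic surface can be real. We deduce this from a theorem on complete intersections in flag varieties of type A, minuscule varieties and their products, and on double covers of such complete intersections: whenever finitely many lines of a given class are expected, all of them can be rational. The results hold over every large field, for instance over $\mathbb{Q}_p$ and $\mathbb{F}_q(\!(t)\!)$, with characteristic two excluded only for double covers. The proof is a sequence of degenerations in which every limit has multiplicity one, so that Hensel's lemma applies at each step.
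\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Enumerative geometry counts solutions over an algebraically closed field. Fulton asked how many of these solutions can be real \cite[p.~55]{Ful}, and the same question makes sense over any ground field. For Schubert problems on Grassmannians all solutions can be real, by work of Sottile for lines \cite{Sot97} and of Vakil in general \cite{Vak}. Here we answer the question for lines that satisfy conditions of arbitrarily high degree: they lie on given hypersurfaces, or are tangent to a hypersurface wherever they meet it.

The classical cases are the $27$ lines on a cubic surface and the $28$ bitangents of a plane quartic, which can all be real by results of Schl\"afli and Pl\"ucker. Sottile raised the corresponding question for rational curves on Calabi--Yau threefolds \cite{Sot03}. Signed counts give lower bounds for the number of real lines on hypersurfaces \cite{FK,OT}. As for the maximum, Brazelton recently found a quintic threefold with $2875$ real lines by a numerical search, and certified it with interval arithmetic \cite{Bra}. Our approach involves no computation, and it works uniformly in the dimension, the degrees and the ground field.

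A field $k$ is \emph{large} if every smooth curve over $k$ with a rational point has infinitely many. Examples are $\mathbb{R}$, algebraically closed fields, and fields that are Henselian for a nontrivial valuation. We call a scheme over a field \emph{split} if it is a finite, possibly empty, disjoint union of reduced rational points.

\subsection*{Everywhere tangent lines and their points of tangency}
A line is \emph{everywhere tangent} to a hypersurface $V(g)\subset\PP^n$ if the restriction of $g$ to the line is a square over the algebraic closure. Finitely many such lines are expected exactly when $g$ has degree $4n-4$. For $n=2$ they are the bitangents of a quartic.

\begin{theorem}[Corollary \ref{cor-tangent}]\label{thm-introA}
Let $k$ be a large field of characteristic not $2$, and let $n\geq2$. There is a smooth hypersurface of degree $4n-4$ in $\PP^n_k$ whose scheme of everywhere tangent lines is split, and such that each of these lines is tangent at $2n-2$ distinct $k$-rational points.
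\end{theorem}

For $n=3$ this gives a real octic surface with $14752$ real quadritangents, which is the complex number found by Schubert \cite{Sch}, each with four real points of tangency.

\subsection*{Lines on complete intersections and on their double covers}
Throughout, $Y$ is a product of split varieties from the following list: partial flag varieties of type A, including projective spaces and Grassmannians; quadrics of even dimension; spinor varieties; the Cayley plane; and the Freudenthal variety. We fix one class of lines on $Y$ and let $Z$ be the variety of these lines. The \emph{degree} of a form on $Y$ is its degree on such a line. See Section~\ref{subsec-lines} for details.

\begin{theorem}[Theorem \ref{thm-ci}]\label{thm-introB}
Let $k$ be a large field. Fix multidegrees for forms $f_1,\dots,f_c$ on $Y$ whose degrees satisfy $\sum(d_\nu+1)=\dim Z$. For a Zariski dense set of such forms over $k$, the scheme of lines on $V(f_1,\dots,f_c)$ is split.
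\end{theorem}

\begin{theorem}[Theorem \ref{thm-double}]\label{thm-introC}
Let $k$ be a large field of characteristic not $2$. Fix multidegrees for $f_1,\dots,f_c$, and an even multidegree for a form $g$ of degree $2s>0$, with $s+\sum(d_\nu+1)=\dim Z$. For a Zariski dense set of such forms over $k$, the scheme of lines on the double cover $y^2=g$ of $V(f_1,\dots,f_c)$ is split, and each line meets the ramification divisor in $s$ distinct $k$-rational points.
\end{theorem}

The numerical hypotheses hold for all Calabi--Yau threefolds of these two kinds. Thus the $29504$ lines on an octic double solid can all be real, or all be defined over $\mathbb{Q}_p$. The same holds for the $540$, $400$, $280$, $196$ and $210$ lines on the Calabi--Yau complete intersections in $\Gr(2,5)$ (two families), $\Gr(2,6)$, $\Gr(2,7)$ and $\Gr(3,6)$, which are counted in \cite{BCKS}. The case of real quintics in $\PP^4$ recovers the maximum found by Brazelton.

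\begin{remark}
For algebraically closed $k$, the theorems show that these schemes of lines are finite and reduced for general forms, in positive characteristic as well. For complete intersections in projective space this is known \cite{DM}. If $Y$ has Picard number greater than one, we treat one class of lines at a time. We make no claim about planes or about curves of higher degree.
\end{remark}

\subsection*{Degenerations of multiplicity one}
The basic step replaces a form $g$ by $hg'+tg''$, with $h$ linear, and lets $t$ tend to zero. Katz studied the limits of lines under such degenerations \cite{Kat}, and the separation into a trace on $V(h)$ and a residual form is that of the Horace method \cite{Hir85}. Once only linear forms remain, we specialize them to eigenvectors of a Borel subgroup, in the spirit of \cite{Hir84}. The principle that multiplicity-free degenerations produce rational solutions comes from \cite{Sot97,Vak}. For double covers we also perturb a double hypersurface, a classical device for locating bitangents; see \cite{BBG} for a recent use.

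Two difficulties arise when the basic step is iterated. The limit problems are no longer problems about lines on complete intersections. Moreover, the different limit problems involve the same forms, so each later degeneration must have multiplicity one for all of them at once. We handle the first difficulty with a class of equations, called \emph{chains}, that is stable under the basic step. We handle the second by choosing the order of the degenerations carefully, in Proposition~\ref{prop-chain}.

\subsection*{Organization of this paper}
Section~\ref{sec-prelim} collects what we need on Hensel's lemma, large fields and Schubert varieties. In Section~\ref{sec-systems} we define the systems of equations that occur as limits. Section~\ref{sec-elim} contains the two inductions, which remove first the chains and then the linear forms. The main theorems are deduced in Section~\ref{sec-main}.

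\section{Preliminaries}\label{sec-prelim}

\subsection{Field conventions}
The field $k$ is arbitrary unless we say that it is large. A \emph{Laurent field} is a field $F=k(\!(t_1)\!)\cdots(\!(t_n)\!)$ with $n\geq0$. Given $F$, we write $R=F[\![t]\!]$ and $K=F(\!(t)\!)$, so that $K$ is again a Laurent field.

\begin{lemma}[Hensel's lemma]\label{lem-hensel}
Let $\cW$ be a separated $R$-scheme of finite type with split special fiber. Then $\cW=\cW^{\mathrm f}\sqcup\cW'$, where $\cW^{\mathrm f}$ is a finite disjoint union of closed subschemes of $\Spec R$ and $\cW'$ has empty special fiber. If $\cW$ is proper, then its generic fiber is split.
\end{lemma}

\begin{proof}
For each point $x$ of the special fiber, $\Spec\cO_{\cW,x}$ is finite over $R$, and it is open and closed in $\cW$ \cite[18.5.11]{EGA}. Since $\cO_{\cW,x}/(t)=F$, the map $R\to\cO_{\cW,x}$ is surjective by Nakayama's lemma. If $\cW$ is proper, then $\cW'$ has closed image in $\Spec R$, so it is empty.
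\end{proof}

\begin{lemma}\label{lem-dense}
Let $\mathcal V\to\A$ be a proper morphism to an affine space over $k$. Suppose that the fiber over some $u\in\A(F)$ is split, where $F$ is a Laurent field. Let $O\subset\A$ be open and dense.
\begin{enumerate}
\item The fiber over some point of $O(K)$ is split.
\item If $k$ is large, the fiber over some point of $O(k)$ is split.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $u+tv$ with $v\in\A(R)$ are Zariski dense in $\A_K$, and their fibers are split by Lemma~\ref{lem-hensel}. This proves (1).

Let $N$ be the number of points in the fiber found in (1). Let $O'\subset O$ be the open set over which the fibers are finite of length at most $N$. The scheme parametrizing a point of $O'$ and $N$ distinct points of its fiber has a $K$-point. By \cite[Proposition~1.1]{Pop}, a large field $L$ is existentially closed in $L(\!(t)\!)$: an $L$-scheme of finite type with an $L(\!(t)\!)$-point has an $L$-point. All fields in the tower from $k$ to $K$ are large, so our scheme has a $k$-point. The corresponding fiber has $N$ rational points and length at most $N$, so it is split.
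\end{proof}

We will also use that $W$ is split whenever there is a finite flat surjection $W'\to W$ with $W'$ split.

\subsection{Lines on flag varieties}\label{subsec-lines}
Let $G$ be a split, semisimple, simply connected and simply laced group over $k$, with a Borel subgroup $B$. For a set $\Sigma$ of simple roots, let $G/P_\Sigma$ be the flag variety whose Picard group has as basis the globally generated line bundles $\cL_\beta$ of the fundamental weights $\omega_\beta$, for $\beta\in\Sigma$. We take $Y=G/P_\Sigma$ and assume that these weights are \emph{minuscule}:
\begin{equation}\label{eq-minuscule}
|\langle\omega_\beta,\gamma^\vee\rangle|\leq1\qquad\text{for all }\beta\in\Sigma\text{ and all roots }\gamma.
\end{equation}
This includes all varieties listed in the introduction.

Fix $\alpha\in\Sigma$. Let $\Sigma'$ be the union of $\Sigma$ with the neighbors of $\alpha$ in the Dynkin diagram, and put
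\[
U=G/P_{\Sigma'},\qquad Z=G/P_{\Sigma'\smallsetminus\{\alpha\}}.
\]
The projection $\rho\colon U\to Z$ is a $\PP^1$-bundle. Its fibers embed in $Y$, and we call them \emph{lines}. They are the curves on which $\cL_\alpha$ has degree $1$ and the other $\cL_\beta$ have degree $0$; see \cite{CC,LM,Str}. A point of $U$ is a line with a point on it.

\begin{example}
For $Y=\PP^n$ we have $Z=\Gr(2,n+1)$. This case suffices for Theorem~\ref{thm-introA}. For $Y=\Gr(r,n)$, the variety $Z$ parametrizes flags of subspaces of dimensions $r-1$ and $r+1$.
\end{example}

\begin{definition}[Forms]
A \emph{form of multidegree} $\mathbf d\in\mathbb Z_{\geq0}^\Sigma$ is a section of $\cL_{\mathbf d}=\bigotimes\cL_\beta^{d_\beta}$ on $Y$. Its \emph{degree} is $d_\alpha$. A section of $\cL_\beta$ is a \emph{linear form of type} $\beta$.
\end{definition}

Put $E=\rho_*\cL_\alpha$ and $\cE_{\mathbf d}=\rho_*\cL_{\mathbf d}$. The bundle $\cE_{\mathbf d}$ is a twist of $\Sym^{d_\alpha}E$ by a line bundle, and a form $g$ defines a section $g|_\ell$ of it, which we regard as a binary form. For each line $\ell$, the map $g\mapsto g|_\ell$ is onto the binary forms of degree $d_\alpha$, since products of linear forms already span.

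\subsection{Schubert varieties of pointed lines}
Schubert varieties are closures of $B$-orbits. They are defined over $k$ and geometrically normal \cite[Theorem~3.2.2]{BK}. Let $\Omega\subset Z$ be a Schubert variety, with open orbit $\Omega^\circ$. Then $\rho^{-1}(\Omega^\circ)$ consists of two orbits, and the smaller one maps isomorphically to $\Omega^\circ$. We denote the closure of the smaller orbit by $\widetilde\Omega$. Every Schubert variety in $U$ has the form $\rho^{-1}(\Omega)$ or $\widetilde\Omega$.

Let $\cN$ be the kernel of the evaluation map $\rho^*E\to\cL_\alpha$ on $U$. It is the homogeneous line bundle of weight $\omega_\alpha-\alpha=s_\alpha\omega_\alpha$.

\begin{lemma}\label{lem-chevalley}
Let $X\subset U$ be a Schubert variety, and let $x$ be a nonzero $B$-semi-invariant section of $\cN|_X$, or of $\cL_\beta|_X$ with $\beta\in\Sigma$. Then the zero scheme of $x$ is a reduced, possibly empty, union of Schubert divisors of $X$.
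\end{lemma}

\begin{proof}
Write $X=X_w$, with $w$ a minimal coset representative, and let $\lambda$ be the weight of the line bundle. The divisor of $x$ is $B$-stable. By Chevalley's formula \cite{Che}, its class is $\sum\langle\lambda,\gamma^\vee\rangle[X_{ws_\gamma}]$, summed over the Schubert divisors $X_{ws_\gamma}$ of $X_w$, with $\gamma$ a positive root. Schubert classes are linearly independent, so these coefficients are the orders of vanishing of $x$. They are at most $1$ by \eqref{eq-minuscule}. A Cartier divisor on a normal variety has no embedded points, so the zero scheme is reduced.
\end{proof}

\begin{lemma}\label{lem-root}
Let $x$ be a nonzero $B$-semi-invariant section of $E|_\Omega$. Then its pullback to $\widetilde\Omega$ is a nonzero $B$-semi-invariant section of $\cN$.
\end{lemma}

\begin{proof}
The section $x$ has no zero on $\Omega^\circ$. Viewed as a section of $\cL_\alpha$ on $\rho^{-1}(\Omega^\circ)$, it therefore vanishes at exactly one point of each line. Its zero set is $B$-stable, so it is the smaller orbit.
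\end{proof}

\section{Systems of conditions and their degenerations}\label{sec-systems}

\subsection{Marked points and chains}
We consider lines with marked points, whose positions are allowed to coincide. For a marked point $p$, let $\cN_p\subset E$ be the corresponding pullback of $\cN$, and let $\pi_p$ be a local generator. Thus $\pi_p$ is a nonzero binary linear form with root $p$, and $\pi_p(p')=0$ is the equation of the diagonal $p=p'$.

For a formal sum $D$ of $|D|$ marked points, let $\pi_D$ be the product of the $\pi_p$. If $\Phi$ is a binary form with $|D|\leq\deg\Phi+1$, then $\Phi|_D=0$ consists of $|D|$ independent linear equations, and it is equivalent to $\Phi=\pi_D\Gamma$ for a unique $\Gamma$. For $|D|=\deg\Phi+1$ it says that $\Phi=0$. On a scheme where a linear form $h$ of type $\alpha$ satisfies $h(p)=0$, we write
\[
h|_\ell=\bar h\,\pi_p .
\]
Here $\bar h$ is a section of $\cN_p$, and its zero scheme is given by $h|_\ell=0$.

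An \emph{unknown} is a variable standing for a form of a specified multidegree.

\begin{definition}[System]\label{def-system}
A \emph{system} $\sigma$ consists of the following data, in which no unknown occurs twice.
\begin{enumerate}
\item A Schubert variety $X$ in $Z$ or in $U$, called the \emph{base}, and a finite set of \emph{ordinary} marked points. These determine a configuration space
\[
C(\sigma)=X\times_ZU\times_Z\cdots\times_ZU,
\]
with one factor $U$ for each ordinary marked point. If $X\subset U$, the point carried by $X$ is one more marked point, denoted $p_*$.
\item Finitely many linear unknowns $h$. Each is \emph{attached} either to a marked point $p$, with the equation $h(p)=0$, or to the line, with the two equations $h|_\ell=0$. The latter is allowed only in type $\alpha$.
\item Finitely many \emph{chains} $(g_1,D_1;\dots;g_r,D_r)$. Here the $g_j$ are unknowns and the $D_j$ are formal sums of marked points. The multidegree of $g_{j+1}$ is that of $g_j$ with the $\alpha$-entry lowered by $|D_j|$, and $|D_r|\leq\deg g_r+1$. A chain introduces projective coordinates $[a_j:b_j]$ for $2\leq j\leq r$, and imposes in turn the equations $\Phi_j|_{D_j}=0$, where
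\begin{equation}\label{eq-chain}
\Phi_1=g_1|_\ell,\qquad \Gamma_j=\Phi_j/\pi_{D_j},\qquad \Phi_j=a_j\,g_j|_\ell+b_j\,\Gamma_{j-1}.
\end{equation}
\end{enumerate}
\end{definition}

To make \eqref{eq-chain} global, let $\cO_1$ be the trivial bundle, and put $\cM_j=\cO_j\otimes\bigotimes_{p\in D_j}\cN_p$. For $j\geq2$, pass to the $\PP^1$-bundle of line bundle quotients $\cO\oplus\cM_{j-1}\to\cO_j$, and let $a_j$ and $b_j$ be the two components of the quotient map. Then $\Phi_j$ is a binary form with values in $\cO_j$, and $\Gamma_j$ has values in $\cM_j$.

We obtain a tower $T(\sigma)$ of $\PP^1$-bundles over $C(\sigma)$ that does not depend on the unknowns. For each value $u$ of the unknowns, the equations define a closed subscheme $W(\sigma)_u\subset T(\sigma)$. We usually omit $u$. The \emph{expected dimension} $\edim\sigma$ is $\dim T(\sigma)$ minus the number of equations, where a chain counts for $\sum|D_j|$ equations.

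\begin{lemma}\label{lem-operations}
Each of the following equations cuts out of $W(\sigma)$ the scheme of a system of expected dimension $\edim\sigma-1$.
\begin{enumerate}
\item $a_j=0$: delete $(g_j,D_j)$ and replace $D_{j-1}$ by $D_{j-1}+D_j$.
\item $b_j=0$: break the chain in two, the second part starting with $g_j$.
\item $\bar h=0$, for $h$ of type $\alpha$ attached to a point: attach $h$ to the line instead.
\item $\pi_p(p')=0$, for two different marked points: identify $p$ and $p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $a_j=0$, the section $b_j$ is invertible and $\Phi_j=b_j\Gamma_{j-1}$. Where $b_j=0$, the section $a_j$ is invertible and $\Phi_j=a_jg_j|_\ell$. This gives (1) and (2). The other two statements follow from the definitions.
\end{proof}

We say that a property holds for \emph{general} $u$ if it holds on a dense open subset, defined over $k$, of the affine space $\A$ of values of the unknowns.

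\begin{lemma}\label{lem-empty}
If $\edim\sigma<0$, then $W(\sigma)_u$ is empty for general $u$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-operations}(1) and induction on the total length of the chains, it suffices to treat the open part of $T(\sigma)$ where all $a_j$ are nonzero. Fix a geometric point there. The equations are then linear in the unknowns. They are independent, because each attached form occurs only in its own equations, and because $g_j\mapsto\Phi_j|_{D_j}$ is surjective when $g_1,\dots,g_{j-1}$ are fixed. So the incidence variety over this open part has dimension at most $\dim\A+\edim\sigma$, and it does not dominate $\A$.
\end{proof}

\subsection{Simultaneous splitting}

\begin{definition}[Solvable list]
A \emph{list} $\cP$ is a finite set of systems of expected dimension $0$, whose unknowns are taken from a common finite set. It is \emph{solvable} if there is a value $u$ of these unknowns over a Laurent field such that $W(\sigma)_u$ is split for every $\sigma\in\cP$.

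A list may have one \emph{distinguished} unknown $\psi$. In that case we also require that, at every point of every $W(\sigma)_u$, the zero scheme of $\psi|_\ell$ in $\ell$ is split.
\end{definition}

Distinguished unknowns are needed only for the points of tangency in Section~\ref{subsec-double}. By Lemma~\ref{lem-dense}(1), the value $u$ can always be taken general. Unknowns that are not distinguished and occur in no system have no effect on solvability.

\begin{lemma}[Degeneration]\label{lem-degeneration}
Let $\cP$ and $\cP'$ be lists. Suppose that the unknowns $u$ of $\cP$ are expressed as polynomials in $t$ and the unknowns $u'$ of $\cP'$, and that the distinguished unknown, if any, is unchanged. Suppose that for general $u'$ over a Laurent field $F$, and each $\sigma\in\cP$, there is a proper $R$-scheme with a morphism to $Z$ such that, as schemes over $Z$,
\begin{itemize}
\item its generic fiber is $W(\sigma)_u$, and
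\item its special fiber is a disjoint union of schemes $W(\sigma')_{u'}$ with $\sigma'\in\cP'$.
\end{itemize}
If $\cP'$ is solvable, then so is $\cP$.
\end{lemma}

\begin{proof}
Choose a general $u'$ that solves $\cP'$. Apply Lemma~\ref{lem-hensel} to the given $R$-schemes, and to the zero scheme of the distinguished unknown in the family of lines over them.
\end{proof}

We call these $R$-schemes \emph{models}, and we say that $\cP$ \emph{reduces to} $\cP'$ if the two are joined by finitely many such steps. Constant models are allowed. Thus we may replace a system by another one that has the same scheme for general $u$.

The special fiber of a model will often be the zero scheme of a product of sections of line bundles. If no two factors have a common zero, it is the disjoint union of the zero schemes of the factors. Each time, the common zeros of two factors will lie in schemes of systems of negative expected dimension, so there are none by Lemma~\ref{lem-empty}.

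\section{Eliminating the unknowns}\label{sec-elim}

\subsection{The last unknown of a chain}
In this subsection, each system has marked points labeled $p_1,\dots,p_m$, and possibly $p_0$. Several labels may name the same marked point, as a result of identifications. Each system also contains linear unknowns $h_1,\dots,h_m$ of type $\alpha$, where $h_j$ is attached either to $p_j$ or to the line. It may contain further data.

An index $j\geq1$ is \emph{live} if $h_j$ is attached to $p_j$. An index $j\geq0$ is \emph{leading} if $p_j$ has not been identified with any $p_{j'}$ with $j'>j$. For a set $J$ of indices, write $p_J=\sum_{j\in J}p_j$. Initial segments of an ordered set may be empty.

\begin{definition}[Ready unknown]
Let $1\leq i\leq m+1$. An unknown $g$ is \emph{ready at level} $i$ in a system if it does not occur there, or if it is the last unknown of a chain and its divisor is $D=p_S+p_Q\neq0$, where
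\begin{itemize}
\item $S$ is an initial segment of the set of live indices $j\geq i$,
\item $Q$ is empty or consists of one index $q<i$, and
\item all indices in $S\cup Q$ are leading.
\end{itemize}
The unknown before $g$ in its chain, if there is one, is its \emph{predecessor}.
\end{definition}

\begin{proposition}\label{prop-chain}
Suppose that $g$ is not distinguished and is ready at level $i$ in every system of $\cP$. Then $\cP$ reduces to a list $\cP'$ in which each system $\sigma'$ comes from some $\sigma\in\cP$ as follows. If $g$ does not occur in $\sigma$, then $\sigma'=\sigma$. Otherwise there is a set $S'\subset S$, with $S'\neq S\cup Q$, such that:
\begin{enumerate}
\item[(a)] The pair $(g,D)$ is deleted. If $g$ has a predecessor, then $p_{S'}$ is added to the divisor of the predecessor. If not, then $S'=\emptyset$.
\item[(b)] The only other changes are that some $h_j$ with $j\geq i$ become attached to the line, some of $p_0,\dots,p_m$ are identified with each other, and new linear unknowns are attached to some of $p_0,\dots,p_m$.
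\item[(c)] The set $S'$ is an initial segment of the indices $j\geq i$ that are live in $\sigma'$.
\item[(d)] Every index that ceases to be leading lies in $(S\cup Q)\smallsetminus S'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use descending induction on $i$.

\smallskip
\emph{Step 1: a single point after a predecessor.} Suppose that in $\sigma$ the unknown $g$ has a predecessor and $D$ is a single point $p$. The last equation of the chain has the form $a\,g(p)+b\,\Gamma(p)=0$. It determines $[a:b]$ unless $g(p)=\Gamma(p)=0$. Let $\sigma'$ be obtained by deleting $(g,p)$. The locus $g(p)=\Gamma(p)=0$ in $W(\sigma')$ is the scheme of a system of expected dimension $-2$: add $p$ to the divisor of the predecessor, and add the separate chain $(g,p)$. Hence $W(\sigma)\cong W(\sigma')$ for general $u$, and we replace $\sigma$ by $\sigma'$, with $S'=\emptyset$.

From now on, whenever $|D|=1$, the pair $(g,D)$ is a whole chain.

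\smallskip
\emph{Step 2: the end of the recursion.} Suppose that $|D|=1$ in every system that contains $g$. This is the case if $i=m+1$. Substitute for $g$ a product $l_1\cdots l_e$ of new linear unknowns of the appropriate types, where the empty product is $1$. The equation $g(p)=0$ becomes $\prod l_\mu(p)=0$. For general values no two factors vanish together, by Lemma~\ref{lem-empty}. So $W(\sigma)$ is the disjoint union of the schemes of the $e$ systems obtained by deleting the chain and attaching one $l_\mu$ to $p$. This proves the proposition in this case.

\smallskip
\emph{Step 3: the degeneration.} Otherwise $|D|\geq2$ in some system, so $i\leq m$ and $\deg g\geq1$. Introduce new unknowns $g'$ and $g''$, and substitute
\begin{equation}\label{eq-horace}
g=h_i\,g'+t\,g''.
\end{equation}
Systems without $g$ are kept, with constant models. For a system $\sigma$ containing $g$ there are three cases.

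\emph{Case 1: $i$ is not live, or $S=\{i\}$ and $Q=\emptyset$.} In the first situation $g|_\ell=tg''|_\ell$. In the second, the chain is $(g,p_i)$ and $g(p_i)=tg''(p_i)$. We replace $g$ by $g''$ in $\sigma$ and take the constant model. If $g$ has a predecessor, the factor $t$ is absorbed by rescaling the last coordinate $a$ of the chain.

\emph{Case 2: $i$ is live and $S=\emptyset$.} The chain is $(g,p_q)$ with $q<i$. We define the model by substituting \eqref{eq-horace} in the equation $g(p_q)=0$. On the special fiber this equation reads
\[
\bar h_i\cdot\pi_{p_i}(p_q)\cdot g'(p_q)=0.
\]
Since $q$ is leading, $p_q$ and $p_i$ are different marked points. By Lemmas~\ref{lem-operations} and~\ref{lem-empty}, the special fiber is the disjoint union of the schemes of three systems. In the first, the chain is deleted and $h_i$ is attached to the line. In the second, the chain is deleted and $p_q$ is identified with $p_i$; the only index that ceases to be leading is $q$. In the third, the chain is replaced by $(g',p_q)$.

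\emph{Case 3: $i\in S$ and $D=p_i+D'$ with $D'\neq0$.} This is the only remaining case, because $S$ is an initial segment of the live indices $j\geq i$. Let $\tau$ be the system obtained from $\sigma$ by replacing $(g,D)$ with
\[
(g'',p_i;\,g',D').
\]
It has expected dimension $1$. Write its last two forms in \eqref{eq-chain} as
\[
\Phi''=a\,g''+b\,\Gamma,\qquad \Phi'=a'g'+b'\,\Phi''/\pi_{p_i},
\]
where $a=1$ and $\Gamma=0$ if $g$ has no predecessor. Define the model inside $W(\tau)\times\Spec R$ by the equation
\begin{equation}\label{eq-model}
a\,b'\,\bar h_i=t\,a'.
\end{equation}
Its two sides are sections of the same line bundle.

On the generic fiber, \eqref{eq-model} forces $b'$ to be invertible and determines $[a':b']$. There we have
\[
a\,g+tb\,\Gamma=a\,h_ig'+t\,\Phi''=\frac{t}{b'}\,\pi_{p_i}\Phi'.
\]
The first equality shows that $\Phi''(p_i)=0$ is equivalent to $(ag+tb\Gamma)(p_i)=0$. Given this, the second shows that $\Phi'|_{D'}=0$ is equivalent to $(ag+tb\Gamma)|_D=0$. So $[a:b]\mapsto[a:tb]$ identifies the generic fiber with $W(\sigma)$.

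The special fiber is the zero scheme of $a\,b'\,\bar h_i$. By Lemmas~\ref{lem-operations} and~\ref{lem-empty}, it is the disjoint union of the schemes of the following systems, where the first occurs only if $g$ has a predecessor.
\begin{enumerate}
\item[(3a)] $a=0$. The point $p_i$ is added to the divisor of the predecessor, which is followed by $(g',D')$. The unknown $g''$ does not occur.
\item[(3b)] $b'=0$. The chain ends with $(g'',p_i)$, and $(g',D')$ is a separate chain.
\item[(3c)] $\bar h_i=0$. The chain ends with $(g'',p_i;g',D')$, and $i$ is no longer live.
\end{enumerate}

\smallskip
\emph{Step 4: eliminating $g'$, and then $g''$.} In every system produced by Step~3, the unknown $g'$ is ready at level $i+1$. Indeed, where it occurs, its divisor is $p_{S\smallsetminus\{i\}}+p_Q$. Apply the induction hypothesis to $g'$, and write $S_1$ for the set called $S'$ there.

In every resulting system, $g''$ is ready at level $i+1$. Systems from Case~1 have not changed, since they do not contain $g'$; if their divisor is $p_i$, we now regard $i$ as the element of $Q$. In systems from (3b) and (3c), the unknown $g''$ is now last in its chain, with divisor $p_{S_1}+p_i$, where $S_1=\emptyset$ in (3b). By (c), the set $S_1$ is an initial segment of the live indices $j\geq i+1$. By (d), the indices in $S_1\cup\{i\}$ are still leading. No other system contains $g''$. So we may apply the induction hypothesis to $g''$. Write $S_2$ for the set that it provides.

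Properties (a) and (b) hold by construction. If $g$ has no predecessor, then $S'=\emptyset$. If it has one, then
\[
S'=\begin{cases}
S_2&\text{in Case 1 and in (3c), where $i$ is not live,}\\
\{i\}\cup S_1&\text{in (3a),}\\
\emptyset&\text{in (3b).}
\end{cases}
\]
In (3a), the index $i$ stays live by (b) at level $i+1$, and the elimination of $g''$ changes nothing. So (c) holds in all cases. We have $S'\neq S\cup Q$ by induction in Case~1 and in (3a), and because $i\notin S'$ in (3b) and (3c). Finally, an index ceases to be leading only in Case~2, where it is the element of $Q$, or when it belongs to the divisor of $g'$ or $g''$ and is not passed to a predecessor. This gives (d).
\end{proof}

\begin{example}
Let $Y=\PP^n$, and let $g$ be a quadric. The chain $(g,p_1+p_2+p_3)$ says that the line lies on $V(g)$. At level $1$ we are in Case~3, with no predecessor. System (3b) describes lines in the hyperplane $V(g')$ on which $h_1$ divides $g''$. System (3c) describes lines in the hyperplane $V(h_1)$ on which $g'$ divides $g''$, and $p_1$ is now the other root of $g''$. These are the two families of limit lines on the reducible quadric $V(h_1g')$.
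\end{example}

\subsection{Linear unknowns}

\begin{proposition}\label{prop-linear}
Every list with no chains and no distinguished unknown is solvable.
\end{proposition}

\begin{proof}
We remove the unknowns one at a time, without introducing others. This suffices: a system of expected dimension $0$ with no equations has a point as base and no ordinary marked points, so its scheme is a rational point.

Let $h$ be a linear unknown of type $\beta$. Choose a basis $x_1,\dots,x_N$ of $H^0(Y,\cL_\beta)$ such that each $V_j=\langle x_1,\dots,x_j\rangle$ is $B$-stable. Say that $h$ is at \emph{stage} $j$ if, in each system $\sigma$ in which $h$ occurs, every element of $V_{j-1}$ satisfies the equations imposed on $h$ identically on $C(\sigma)$. Initially $h$ is at stage $1$. At stage $N+1$ it cannot occur at all, because $\cL_\beta$ is globally generated. It is therefore enough to replace an unknown $h$ at stage $j\leq N$ by an unknown $h'$ at stage $j+1$.

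We first arrange that every base has the form $\widetilde\Omega$. If the base is $\rho^{-1}(\Omega)$, we regard $p_*$ as an ordinary marked point and the base as $\Omega$. If the base is $\Omega$, we replace it by $\widetilde\Omega$, which adds a new point $p_*$. The map $\widetilde\Omega\to\Omega$ is an isomorphism over $\Omega^\circ$, and on both sides the complement is a union of Schubert varieties of smaller dimension. By Lemma~\ref{lem-empty}, the scheme of the system is unchanged for general $u$. The stage of $h$ is unchanged too.

Now substitute
\[
h=x_j+t\,h'.
\]
Consider a system that contains $h$, with base $X=\widetilde\Omega$. If $x_j$ satisfies the equations imposed on $h$ identically, we replace $h$ by $h'$ and take the constant model. Otherwise there are three cases.

\emph{Case 1: $h$ is attached to $p_*$, or $\beta\neq\alpha$.} A linear form of type $\beta\neq\alpha$ is constant on lines, so in either situation the equation is $h(p_*)=0$. We define the model by substitution. Since $V_{j-1}$ vanishes at $p_*$, the section $x_j(p_*)$ of $\cL_\beta|_X$ is $B$-semi-invariant, and it is nonzero. By Lemma~\ref{lem-chevalley}, its zero scheme is a reduced union of Schubert divisors $X'$. For each of these we take the system with base $X'$ and with $h$ deleted.

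In the other two cases $\beta=\alpha$, and $V_{j-1}$ vanishes on all lines of $\Omega$. So $x_j|_\ell$ is a nonzero $B$-semi-invariant section of $E|_\Omega$. By Lemma~\ref{lem-root} we can write $x_j|_\ell=\bar x_j\,\pi_{p_*}$ on $X$. By Lemma~\ref{lem-chevalley}, the zero scheme of $\bar x_j$ is a reduced union of Schubert divisors $X'$.

\emph{Case 2: $h$ is attached to an ordinary marked point $p$.} We again define the model by substitution. On the special fiber the equation is $\bar x_j\cdot\pi_{p_*}(p)=0$. We take the systems with bases $X'$, and the system in which $p$ is identified with $p_*$, all with $h$ deleted.

\emph{Case 3: $h$ is attached to the line.} We define the model by the equations
\[
h'(p_*)=0,\qquad \bar x_j+t\,\bar h'=0.
\]
On the generic fiber they are equivalent to $h|_\ell=0$. We take the systems with bases $X'$, in which $h$ is replaced by $h'$ attached to $p_*$. Note that $V_j$ vanishes at $p_*$.

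All the new systems have expected dimension $0$. Two different divisors $X'$ meet in a union of smaller Schubert varieties. In Case~2, imposing $p=p_*$ over some $X'$ gives expected dimension $-1$. So by Lemma~\ref{lem-empty}, for general values, each point of the special fiber lies on exactly one of the listed divisors. Their union is reduced, so it coincides with that one divisor near the point. Hence the special fiber is the disjoint union of the schemes of the new systems. In the new list, $h'$ is at stage $j+1$.
\end{proof}

\section{Rationality of lines and of points of tangency}\label{sec-main}

Fix a Schubert variety $\Omega\subset Z$. The theorems in the introduction are the case $\Omega=Z$. For forms $f=(f_1,\dots,f_c)$ of fixed multidegrees and of degrees $d_1,\dots,d_c$, let $\cF(f)\subset\Omega$ be the zero scheme of the sections $f_\nu|_\ell$.

\subsection{Complete intersections}

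\begin{theorem}\label{thm-ci}
Let $k$ be large, and suppose that $\sum(d_\nu+1)=\dim\Omega$. Then $\cF(f)$ is split for a Zariski dense set of $f$ defined over $k$.
\end{theorem}

\begin{proof}
Define a system $\sigma$ with base $\Omega$ as follows. For each $\nu$, put $m=d_\nu+1$ and take new marked points $p_1,\dots,p_m$, new linear unknowns $h_j$ of type $\alpha$ attached to $p_j$, and the chain $(f_\nu,p_1+\dots+p_m)$. The equations of this chain say that $f_\nu|_\ell=0$, and $\edim\sigma=0$.

Each $f_\nu$ is ready at level $1$ with respect to its own marked points, and eliminating it does not affect the data belonging to the others. By Proposition~\ref{prop-chain}, applied $c$ times, the list $\{\sigma\}$ reduces to a list without chains. So it is solvable, by Proposition~\ref{prop-linear} and Lemma~\ref{lem-degeneration}.

Choose values over a Laurent field for which $W(\sigma)$ is split. The fiber of $W(\sigma)\to\cF(f)$ over $\ell$ is the product of the zero schemes of the forms $h_j|_\ell$. As $W(\sigma)$ is finite, none of these forms is zero, so the map is an isomorphism. Thus $\cF(f)$ is split, and we conclude by Lemma~\ref{lem-dense}(2).
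\end{proof}

\subsection{Double covers}\label{subsec-double}
Assume that the characteristic of $k$ is not $2$. Fix a multidegree $\mathbf s$ of degree $s\geq1$. For a form $g$ of multidegree $2\mathbf s$, the scheme of lines on the double cover $y^2=g$ is
\[
\cD(f,g)=\{(\ell,y)\;:\;\ell\in\cF(f),\ y\in\cE_{\mathbf s}|_\ell,\ y^2=g|_\ell\}.
\]
Let $\cD^+(f,g)$ be the scheme of triples $(\ell,y,p)$ with $(\ell,y)\in\cD(f,g)$, $p\in\ell$ and $y(p)=0$. Squaring binary forms is a finite morphism, since it is homogeneous and sends only $0$ to $0$. So both schemes are fibers of proper families over the space of all $(f,g)$.

We will take $g=\varphi^2+t\psi$. The limits are then the lines on which $\varphi$ divides $\psi$, so we treat these first.

\begin{proposition}\label{prop-divides}
Suppose that $s+\sum(d_\nu+1)=\dim\Omega$. Over some Laurent field there are forms $f$, and forms $\varphi$ and $\psi$ of multidegrees $\mathbf s$ and $2\mathbf s$, such that:
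\begin{enumerate}
\item $\varphi|_\ell\neq0$ and $\psi|_\ell\neq0$ at every point of $\cF(f)$;
\item the scheme $W_0=\{(\ell,w):\ell\in\cF(f),\ w\in\cE_{\mathbf s}|_\ell,\ 2w\,\varphi|_\ell=\psi|_\ell\}$ is split;
\item at every point of $W_0$, the form $\psi|_\ell$ has $2s$ distinct rational roots.
\end{enumerate}
\end{proposition}

\begin{proof}
Form a system $\sigma$ from the data for $f_1,\dots,f_c$ in the proof of Theorem~\ref{thm-ci}, together with the chain
\[
(\psi,\ q_1+\dots+q_s;\ \varphi,\ p_1+\dots+p_{s+1}).
\]
Here all marked points are new, a new linear unknown $h_j$ of type $\alpha$ is attached to each $p_j$, and nothing is attached to the $q_j$. These data add $2s+2$ dimensions and $3s+2$ equations, so $\edim\sigma=0$. We claim that $\{\sigma\}$, with $\psi$ distinguished, is solvable.

Apply Proposition~\ref{prop-chain} to $f_1,\dots,f_c$ and to $\varphi$. We reach a list $\cP_1$ in which every system $\sigma_1$ has only one chain, of the form
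\[
(\psi,\ q_1+\dots+q_s+p_{S'}).
\]
The set $S'$ is an initial segment of the live indices, its elements are leading, and $|S'|\leq s$. The points $q_j$ occur nowhere else. Let $\sigma_0$ be obtained from $\sigma_1$ by deleting all $q_j$, and let $\sigma_2$ be obtained by replacing them with a single new point $p_0$. Let $\cP_2$ be the list of the systems $\sigma_2$, with no distinguished unknown. In $\cP_2$ the unknown $\psi$ is ready at level $1$, with $Q=\{0\}$. So $\cP_2$ is solvable, by Propositions~\ref{prop-chain} and~\ref{prop-linear}.

Take general values that solve $\cP_2$. On $W(\sigma_0)$ we have the binary form $\Gamma=\psi|_\ell/\pi_{p_{S'}}$, of degree at least $s$. Its zero scheme in the family of lines over $W(\sigma_0)$ is $W(\sigma_2)$. Since that scheme is split, $\Gamma$ is nowhere the zero form, and $W(\sigma_2)\to W(\sigma_0)$ is finite, flat and surjective. Therefore $W(\sigma_0)$ is split, and at each of its points $\Gamma$ has simple rational roots. The fibers of $W(\sigma_1)\to W(\sigma_0)$ are the schemes of ordered $s$-tuples of distinct roots of $\Gamma$, so $W(\sigma_1)$ is split.

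The labels $p_j$ with $j\in S'\cup\{0\}$ name different marked points of $\sigma_2$, because these indices are leading. By Lemmas~\ref{lem-operations}(4) and~\ref{lem-empty}, no two of these points coincide anywhere on $W(\sigma_2)$. Hence $\psi|_\ell=\pi_{p_{S'}}\Gamma$ has simple rational roots. So $\cP_1$ is solvable with $\psi$ distinguished, and the claim follows.

Now take general values that solve $\{\sigma\}$. Then (1) holds by Lemma~\ref{lem-empty}, since the vanishing of $\varphi$ or of $\psi$ on a line is more than $s$ conditions. On $W(\sigma)$ we have
\[
\psi|_\ell=\pi_{q_1}\cdots\pi_{q_s}\Gamma_1,\qquad a\,\varphi|_\ell+b\,\Gamma_1=0,
\]
and (1) shows that $a$ and $b$ are invertible. Put $w=-\frac{a}{2b}\pi_{q_1}\cdots\pi_{q_s}$. This identifies $W(\sigma)$ with the scheme that parametrizes a point $(\ell,w)$ of $W_0$, an ordering of the roots of the nonzero form $w$, and a zero on $\ell$ of each attached linear form. As $W(\sigma)$ is finite, none of these linear forms vanishes on $\ell$. The map $(\PP^1)^s\to\PP^s$ that forgets the ordering is finite and flat. So $W(\sigma)\to W_0$ is finite, flat and surjective, which gives (2). Statement (3) holds because $\psi$ is distinguished.
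\end{proof}

\begin{theorem}\label{thm-double}
Let $k$ be large, of characteristic not $2$, and suppose that $s+\sum(d_\nu+1)=\dim\Omega$. Then $\cD(f,g)$ and $\cD^+(f,g)$ are both split for a Zariski dense set of $(f,g)$ defined over $k$.
\end{theorem}

\begin{proof}
Take $f$, $\varphi$ and $\psi$ over a Laurent field $F$ as in Proposition~\ref{prop-divides}, and put $g=\varphi^2+t\psi$. Consider the $R$-scheme
\[
\cW=\{(\ell,w)\;:\;\ell\in\cF(f),\ 2w\,\varphi|_\ell+t\,w^2=\psi|_\ell\}.
\]
Its special fiber is the split scheme $W_0$. The substitution $y=\varphi|_\ell+tw$ identifies its generic fiber with $\cD(f,g)$. By Lemma~\ref{lem-hensel}, the generic fiber of $\cW^{\mathrm f}$ is a split open subscheme of $\cD(f,g)$.

Let $(\ell,y)$ be a point of $\cD(f,g)$ over a finite extension of $K$, with valuation ring $R'$. The line $\ell$ extends over $R'$, since $\cF(f)$ is proper. By Gauss's lemma, $y$ has coefficients in $R'$. Its reduction agrees up to sign with that of $\varphi|_\ell$, which is nonzero by Proposition~\ref{prop-divides}(1). Suppose that the sign is $+$. Then $y+\varphi|_\ell$ has nonzero reduction, and
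\[
w\,(y+\varphi|_\ell)=\psi|_\ell .
\]
By Gauss's lemma again, $w$ has coefficients in $R'$. So the point extends to $\cW(R')$, and therefore lies on $\cW^{\mathrm f}$.

It follows that $\cD(f,g)$ is covered by the generic fiber of $\cW^{\mathrm f}$ and its image under $y\mapsto-y$. Hence it is split. At each of its points, $\pm y$ reduces to the value of $\varphi|_\ell$ at a point of $W_0$. That form divides $\psi|_\ell$, so it has simple rational roots. By Hensel's lemma so does $y$, and $\cD^+(f,g)$ is split. We conclude by applying Lemma~\ref{lem-dense}(2) to the disjoint union of the two families.
\end{proof}

\begin{corollary}\label{cor-tangent}
Let $k$ be large, of characteristic not $2$, and let $n\geq2$. There is a smooth hypersurface $V(g)\subset\PP^n_k$ of degree $4n-4$ whose scheme of everywhere tangent lines is split, and such that each of these lines is tangent at $2n-2$ distinct $k$-rational points.
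\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm-double} with $Y=\PP^n$, $\Omega=Z$, $c=0$ and $s=2n-2$. By density we may take $V(g)$ smooth. Since $\cD^+(g)$ is finite, $y$ is nonzero at every point of $\cD(g)$. The scheme of everywhere tangent lines is thus the quotient of $\cD(g)$ by the free involution $y\mapsto-y$, and the points of tangency are the roots of $y$.
\end{proof}

\begin{remark}
The split schemes above have the classical number of points. Indeed, for $\Omega=Z$, the scheme $\cF(f)$ in Theorem~\ref{thm-ci} is the zero scheme of a section of a vector bundle of rank $\dim Z$. Likewise, the quotient of $\cD(f,g)$ by $y\mapsto-y$ is the common zero scheme of $f$ and of the section of $\cE_{2\mathbf s}/\cO(-2)$ induced by $g$, on the bundle of one-dimensional subspaces of $\cE_{\mathbf s}$. In both cases the number of points is a top Chern number, which does not depend on the ground field.
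\end{remark}

\end{document}
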